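\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tmin}{\tau_{\min}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Non-uniqueness of piecewise constant self-similar solutions\\ of the two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Riemann problems for the two-dimensional compressible Euler equations with a convex equation of state. We show that entropy solutions need not be unique even among piecewise constant functions with finitely many straight edges. For one convex pressure law, a four-quadrant problem has infinitely many such solutions, and each of their edges is a uniformly stable Lax shock. Two piecewise constant solutions with the same data exist for every convex pressure law with $\rho p'<p/2$ at some density, and for the full Euler equations of a van der Waals gas with large heat capacity. For bounded radial self-similar solutions with inflow data, the condition $\rho p'\geq p/2$ is necessary and sufficient for uniqueness. The ideal gas is not covered by the non-uniqueness results.
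\end{abstract}

\section{Introduction}

\subsection{Outline and motivation}

Consider the 2d isentropic Euler equations
\[
\rho_t+\dv(\rho v)=0,\qquad (\rho v)_t+\dv(\rho v\otimes v)+\nabla p(\rho)=0,
\]
together with the energy inequality. Let $p'>0$ and $(\rho p)''>0$, so that the system is hyperbolic and sound waves are genuinely nonlinear. For \emph{Riemann data}, which are constant along rays from the origin, one looks for solutions that depend only on $\xi=x/t$.

If $\xi$ is a scalar, as in 1d Riemann problems and in steady supersonic 2d flow, the small-amplitude picture is complete. Elling and Roberts \cite{ER1,ER2} proved that a self-similar entropy solution which is close to a constant in $L^\infty$ is a special function of bounded variation (SBV), and that forward in time it is Lax's solution.

The question behind that work is which class of functions gives uniqueness when $\xi\in\R^2$. Elling \cite{E} found numerically two entropy solutions with the same Riemann data. Convex integration has since shown that $L^\infty$ is too large a class \cite{DS,CDK}. Its solutions are built from oscillations on all scales, however. So it remained possible that uniqueness holds in SBV, or at least for flows with finitely many smooth pieces separated by stable shocks.

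We show that for general convex equations of state it does not:
\begin{enumerate}
\item For one pressure law, the four-quadrant problem in which gas of constant density moves towards the origin has \emph{infinitely many} piecewise constant solutions. Each has finitely many edges, and every edge is a uniformly stable Lax shock (Theorem~\ref{th:four}).
\item For \emph{every} convex pressure law with $p(0+)=0$ such that
\begin{equation}\label{soft}
\rho p'(\rho)<\tfrac12p(\rho)\quad\text{for some }\rho,
\end{equation}
there are Riemann data with two piecewise constant solutions containing only Lax shocks (Theorem~\ref{th:baro}). Theorem~\ref{th:full} is a version for the full Euler equations. Both apply to the van der Waals gas, in a range of temperatures where its equation of state is convex.
\item For radial inflow data, bounded radial self-similar entropy solutions are always unique if and only if \eqref{soft} fails (Theorem~\ref{th:radial}).
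\end{enumerate}
The solutions in the first item contain no vacuum and no vorticity. Hence no condition on regularity can restore uniqueness, and neither can any test on individual jumps that accepts uniformly stable Lax shocks.

The mechanism is the following. A stream moving towards the origin can be brought to rest by a shock, whose speed $\sigma$ is determined by the stream. A self-similar solution results if the shock sits at distance $\sigma$ from the origin of the $\xi$-plane. If the stream is allowed to travel further in, it is compressed and $\sigma$ changes. For an ideal gas $\sigma$ increases, so at most one position fits. For a softer gas $\sigma$ can decrease fast enough for a second position to fit. To make this exact with constant states, we compress the stream by oblique shocks that bounce between two lines of symmetry.

\subsection{Related work}

The closest result on the same problem is due to Chiodaroli, De Lellis and Kreml \cite{CDK}. Building on \cite{DS}, they found planar Riemann data with infinitely many bounded entropy solutions. See \cite{KKMM} for the full Euler equations and \cite{H} for recent work on contact discontinuities. These constructions give no bound on the variation. The four-quadrant problem was formulated by Zhang and Zheng \cite{ZZ}.

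Non-uniqueness with finitely many waves is known in other settings. Smith \cite{S} showed that the 1d Riemann problem for the full Euler equations can have several solutions if the wave curves are not monotone; see also \cite{MP}. That does not happen for the pressure laws above, whose 1d Riemann problem has at most one self-similar BV entropy solution \cite[Section 8]{CDK}. In elastodynamics, Pericak-Spector and Spector \cite{PS} constructed a second radial solution by opening a cavity.

Our building blocks are classical. The choice between a weak and a strong reflected shock goes back to von Neumann \cite{CF,ChF}. Normally the two choices belong to different initial data; here they do not. The radial inflow problem is Noh's \cite{N}, and the linear stability of its expanding shock for general equations of state is studied in \cite{HV}. The negation of \eqref{soft} is McCann's condition for displacement convexity in the plane \cite{Mc}. We know of no earlier 2d Riemann problem for a convex pressure law with two piecewise smooth entropy solutions.

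\subsection{Overview}

Sections \ref{sec:eos} and \ref{sec:jump} contain the assumptions and the jump conditions. Section \ref{sec:four} gives the four-quadrant example and needs only algebra. In Section \ref{sec:stop} we differentiate $\sigma$. The formula is applied to piecewise constant solutions in Section \ref{sec:gen} and to radial solutions in Section \ref{sec:rad}. Section \ref{sec:comp} explains why the ideal gas is out of reach, and the appendix treats the van der Waals gas.

\section{Equations of State and Entropy Solutions}\label{sec:eos}

The full Euler equations are
\begin{equation}\label{euler}
\begin{aligned}
\rho_t+\dv(\rho v)&=0,\\
(\rho v)_t+\dv(\rho v\otimes v)+\nabla p&=0,\\
(\rho e+\tfrac12\rho|v|^2)_t+\dv\big((\rho e+\tfrac12\rho|v|^2+p)v\big)&=0.
\end{aligned}
\end{equation}
The internal energy $e$ is a function of the specific volume $\tau=1/\rho$ and the entropy $S$. Pressure, temperature, enthalpy, sound speed and Gr\"uneisen coefficient are given by
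\[
p=-e_\tau,\qquad T=e_S,\qquad h=e+p\tau,\qquad c^2=-\tau^2p_\tau,\qquad \Gamma=\tau p_S/T.
\]

\begin{assumption}\label{as:convex}
On its open domain, $e$ is smooth with positive definite Hessian, $T>0$, and $p_{\tau\tau}>0$.
\end{assumption}

This is what we mean by a \emph{convex} equation of state, and it is assumed throughout. Some results concern a special case.

\begin{assumption}\label{as:baro}
The pressure is a smooth function $P(\tau)$ on $]\tmin,\infty[$, where $\tmin\geq0$, with
\[
P'<0<P'',\qquad P(\tmin+)=\infty,\qquad P(\infty)=0.
\]
The internal energy is $e=E(\tau)+\exp S$, where $E'=-P$.
\end{assumption}

In this case $\Gamma=0$, and the first two lines of \eqref{euler} form the isentropic system with $p(\rho)=P(1/\rho)$. The condition $P''>0$ is the same as $(\rho p)''>0$. Convexity gives $c^2\leq2\tau P(\tau/2)$ for large $\tau$, so
\begin{equation}\label{csmall}
c^2=o(\tau)\quad\text{as }\tau\to\infty.
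\end{equation}

\begin{definition}
An \emph{entropy solution} is a weak solution of \eqref{euler} with values in a compact subset of phase space that attains its initial data in $L^1_{\rm loc}$ and satisfies $(\rho S)_t+\dv(\rho Sv)\geq0$. For the isentropic system the entropy inequality is instead the third line of \eqref{euler}, with $E$ in place of $e$ and $\leq$ in place of $=$.
\end{definition}

\section{Self-Similar Solutions and Jump Conditions}\label{sec:jump}

\begin{definition}
A function of $\xi=x/t$ is \emph{piecewise constant} if the $\xi$-plane is divided into finitely many polygons, possibly unbounded, on each of which it is constant. We call these polygons \emph{cells}.
\end{definition}

Take an edge between states $U_-$ and $U_+$, with unit normal $\nu$ pointing towards $U_-$. Write $[g]=g_+-g_-$, and let $q_\pm=(\xi-v_\pm)\cdot\nu$ for $\xi$ on the edge. The edge is a \emph{contact} if $q_\pm=0$ and $[p]=0$. It is a \emph{shock} from $U_-$ to $U_+$ if $\tau_+<\tau_-$ and
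\begin{gather}
[v]=(q_--q_+)\nu,\qquad \rho_-q_-=\rho_+q_+=:m>0,\qquad [p]=m(q_--q_+),\label{RH}\\
[h+\tfrac12q^2]=0.\label{RHe}
\end{gather}
A shock is \emph{admissible} if $[S]>0$ and the Lax inequalities $q_->c_-$, $q_+<c_+$ hold. For the isentropic system, \eqref{RHe} and $[S]>0$ are replaced by the requirement that energy is dissipated.

\begin{lemma}\label{lem:jump}
Let $\tau_+<\tau_-$, $[p]>0$ and $[v]\neq0$.

(a) Conditions \eqref{RH} hold on the line through $X$ with normal $\nu=[v]/|[v]|$ if and only if
\begin{equation}\label{jump}
(X-v_-)\cdot[v]=\tau_-[p],\qquad (X-v_+)\cdot[v]=\tau_+[p].
\end{equation}

(b) Under Assumption \ref{as:baro}, such a jump is an admissible shock of the isentropic system. For each $S_-$ there is exactly one $S_+$ that makes it an admissible shock of \eqref{euler}.
\end{lemma}

\begin{proof}
By definition $q_--q_+=|[v]|$, and \eqref{jump} says $\rho_\pm q_\pm=[p]/|[v]|$. This proves (a). For (b), the chord slope $m^2=[p]/(\tau_--\tau_+)$ lies strictly between the values $-P'(\tau_\pm)=\rho_\pm^2c_\pm^2$, which gives the Lax inequalities. By convexity,
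\begin{equation}\label{area}
A:=\tfrac12(p_-+p_+)(\tau_--\tau_+)-\int_{\tau_+}^{\tau_-}P\,d\tau>0.
\end{equation}
The isentropic shock dissipates energy at the rate $mA$ per unit length, and \eqref{RHe} is equivalent to $[\exp S]=A$.
\end{proof}

All our piecewise constant solutions are built in a wedge
\[
\Omega_\alpha=\{0<\arg\xi<\alpha\},\qquad \alpha=\pi/k,\quad k\geq3\text{ an integer}.
\]
We call its two sides \emph{walls}, although they are only lines of symmetry.

\begin{lemma}\label{lem:wedge}
Let $U$ be piecewise constant on $\Omega_\alpha$, with only admissible shocks and contacts as edges. Suppose that in every cell with a side on a wall, the velocity is parallel to that wall or zero. Then the extension of $U$ by repeated reflection in the walls is an entropy solution on $\R^2$. Its initial data are constant on at most $2k$ sectors if $U$ has at most two unbounded cells, and they depend only on $U$ outside any given bounded set.
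\end{lemma}

\begin{proof}
The extension has no jump across a wall. On each remaining edge the Rankine--Hugoniot conditions and the entropy inequality hold. The vertices trace out finitely many lines in space-time, which contribute nothing to the divergence of a bounded field. The initial value at $x$ is the limit of $U(x/t)$ as $t\downarrow0$. The sectors adjacent to a wall merge with their mirror images, so there are at most $2k$ of them.
\end{proof}

To an admissible shock we attach the numbers
\[
r=\frac{\rho_+}{\rho_-},\qquad M=\frac{q_+}{c_+},\qquad \kappa=M^2(r-1)=\frac{[p]}{\rho_+c_+^2},
\]
and, with $\Gamma$ evaluated at $U_+$,
\begin{equation}\label{NDD}
N=1-(1+\Gamma)\kappa,\qquad D=1-\Gamma\kappa+M^2,\qquad \Delta=N+D.
\end{equation}
The first of these has a well-known meaning.

\begin{theorem}[Majda \cite{Ma}; see also {\cite[Chapter 15]{BS}}]\label{th:majda}
An admissible shock satisfies the uniform stability condition with respect to multidimensional perturbations if and only if $N>0$. For the isentropic system the same holds with $\Gamma=0$.
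\end{theorem}

Under Assumption \ref{as:baro}, uniform stability therefore means
\begin{equation}\label{stable}
-P'(\tau_+)>[p]/\tau_+.
\end{equation}

\section{Four Quadrants}\label{sec:four}

In this section $\alpha=\pi/4$. We first choose states that satisfy \eqref{jump}, and then pass a convex pressure law through them.

\subsection{Three Shocks Through a Point}

\begin{lemma}\label{lem:three}
Let $0<\lambda<1$ and $\mu=1+\lambda+\lambda^2$. Let $U$ have volume $\tau$, pressure $p$ and velocity $(-a,-a)$, where $a>0$. Put $g=a^2/\tau$ and $X=(\lambda a,0)$. Then each of the following jumps satisfies \eqref{jump}. In each case $U_-$ lies on the side of the line where the left-hand side of its equation is larger.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
U_-\to U_+&\text{new volume}&\text{new pressure}&\text{new velocity}&\text{line}\\\hline
U^0\to U&\frac{2+\lambda}{\lambda}\tau&p-\lambda g&(-2a,0)&\xi_1-\xi_2=\lambda a\\
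U\to U^*&\frac{\lambda}{2+\lambda}\tau&p+(2+\lambda)g&(0,0)&\xi_1+\xi_2=\lambda a\\
U\to U^\sharp&\frac{\lambda}{\mu}\tau&p+\mu g&(-(1-\lambda)a,0)&\lambda\xi_1+\xi_2=\lambda^2a
\end{array}
\]
\end{lemma}

\begin{proof}
The velocity jumps are $(a,-a)$, $(a,a)$ and $(\lambda a,a)$. Both sides of the first equation in \eqref{jump} equal $(2+\lambda)a^2$, $(2+\lambda)a^2$ and $\mu a^2$, respectively. Both sides of the second equal $\lambda a^2$ in all three cases.
\end{proof}

Thus at $X$ the stream $U$ can either be stopped, or be turned parallel to the lower wall. The shock that turns it meets the upper wall at $X^\sharp=\frac{\lambda^2a}{1+\lambda}(1,1)$, and $|X^\sharp|<|X|$. After the reflection that exchanges the two walls, the pair $(U^\sharp,X^\sharp)$ again has the form of $(U,X)$. We can therefore iterate. Starting from $\lambda_1=1/8$, $a_1=\tau_1=1$ and any $p_1$, we obtain states $U_j$ and points $X_j$ on alternating walls, with
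\[
\lambda_{j+1}=\frac{2\lambda_j^2}{1-\lambda_j^2}<\lambda_j,\qquad a_{j+1}=\frac{1-\lambda_j}{\sqrt2}\,a_j,\qquad \tau_{j+1}=\frac{\lambda_j}{\mu_j}\tau_j,\qquad p_{j+1}=p_j+\mu_jg_j.
\]
Let $U_j^*$ be the stopped state belonging to $U_j$, and let $U_0$ be the state $U^0$ belonging to $U_1$. Since $\lambda_j\leq1/8$,
\begin{equation}\label{growth}
\frac{g_{j+1}}{g_j}=\frac{(1-\lambda_j)(1-\lambda_j^3)}{2\lambda_j}>3.4>3+\lambda_j.
\end{equation}

\subsection{The Pressure Law}

For two states $U,\tilde U$ let $C(U,\tilde U)=(\tilde p-p)/(\tau-\tilde\tau)$. The right-hand sides of \eqref{stable} for our shocks are
\[
K_j=\frac{p_j-p_{j-1}}{\tau_j},\qquad K_j^*=\frac{p_j^*-p_j}{\tau_j^*}\qquad(j\geq1).
\]

\begin{lemma}\label{lem:chain}
Along the list
\begin{equation}\label{list}
U_0,\ U_1,\ U_2,\ U_1^*,\ U_3,\ U_2^*,\ U_4,\ U_3^*,\ \dots
\end{equation}
the volumes decrease strictly to $0$ and the pressures increase strictly to $\infty$. Moreover
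\[
C(U_0,U_1)<K_1<C(U_1,U_2)<K_2,
\]
and for $j\geq1$,
\begin{equation}\label{chain}
K_{j+1}<C(U_{j+1},U_j^*)<K_j^*<C(U_j^*,U_{j+2})<K_{j+2}.
\end{equation}
\end{lemma}

\begin{proof}
The first four numbers are $1/128$, $1/8$, $\mu_1^2/(1+\lambda_1^2)$ and $8\mu_1^2$. Now fix $j$ and write $\lambda=\lambda_j$, $\mu=\mu_j$. We have
\[
\frac{\tau_j^*}{\tau_{j+1}}=\frac{\mu}{2+\lambda}\in\;]\tfrac12,1[,\qquad \frac{\tau_{j+2}}{\tau_{j+1}}<\frac18,\qquad p_j^*-p_{j+1}=(1-\lambda^2)g_j>0,
\]
and by \eqref{growth},
\begin{equation}\label{gap}
p_{j+2}-p_j^*=\mu_{j+1}g_{j+1}-(1-\lambda^2)g_j>(2+\lambda)g_j=p_j^*-p_j.
\end{equation}
This gives the monotonicity and the limits. In units of $g_j/(\lambda\tau_j)$, the first three numbers in \eqref{chain} are $\mu^2$, $\mu(2+\lambda)$ and $(2+\lambda)^2$, which increase. The third inequality follows from \eqref{gap} and $\tau_j^*-\tau_{j+2}<\tau_j^*$. The last follows from $p_{j+2}-p_j^*<p_{j+2}-p_{j+1}$ and $\tau_j^*-\tau_{j+2}>\tau_{j+2}$.
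\end{proof}

\begin{lemma}\label{lem:law}
For a suitable $p_1$ there is a pressure law satisfying Assumption \ref{as:baro}, with $\tmin=0$, that passes through all the states \eqref{list} and satisfies $-P'(\tau_j)>K_j$ and $-P'(\tau_j^*)>K_j^*$ for all $j\geq1$.
\end{lemma}

\begin{proof}
Prescribe $-P'(\tau_0)=1/256$. At each later state of the list, prescribe $-P'$ strictly between its number $K$ and the value of $C$ on the next chord. By Lemma \ref{lem:chain}, the prescribed slopes and the chord slopes strictly interlace.

On the interval between two consecutive volumes, matching values and slopes amounts to prescribing the integral and the centre of mass of $P''$. Interlacing says that the integral is positive and that the centre lies inside the interval. Choose a smooth positive function on $]0,\infty[$ so small that, after it is subtracted, these two properties persist on every interval. On each interval, add a non-negative bump with the remaining integral and centre. On $]\tau_0,\infty[$, arrange in the same way that $P''$ has integral $1/256$ and a finite first moment.

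The resulting $P$ is smooth, $P'<0<P''$, $P(0+)=\infty$, and $P(\infty)$ is finite. Changing $p_1$ adds a constant to all pressures, so we may take $P(\infty)=0$.
\end{proof}

\subsection{Infinitely Many Solutions}

\begin{theorem}\label{th:four}
There is a pressure law satisfying Assumption \ref{as:baro} for which the Riemann data
\[
\rho=\tfrac1{17},\qquad v=-2\mathbf e\quad\text{on the quadrant bisected by }\mathbf e,\qquad \mathbf e\in\{(\pm1,0),(0,\pm1)\},
\]
have infinitely many piecewise constant entropy solutions. Every edge of each solution is an admissible and uniformly stable shock. This holds for the isentropic system, and for \eqref{euler} with constant initial entropy.
\end{theorem}

\begin{proof}
Take $P$ from Lemma \ref{lem:law} and fix $J\geq1$. Let $Y_J$ be the foot of the perpendicular from $X_J$ to the opposite wall. Cut $\Omega_{\pi/4}$ along the ray from $X_1$ in the direction $(1,1)$, and along the segments
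\[
X_1X_2,\quad X_2X_3,\quad\dots,\quad X_{J-1}X_J,\quad X_JY_J.
\]
The cuts do not cross, because $|X_j|$ decreases and $|Y_J|<|X_J|$. They divide the wedge into a chain of cells. Put $U_0$ below the ray, then $U_1,\dots,U_J$ in the successive cells, and $U_J^*$ in the triangle $0X_JY_J$.

By Lemmas \ref{lem:three} and \ref{lem:jump} every edge is an admissible shock. For \eqref{euler} we assign $S$ successively along the chain. The shocks are uniformly stable by \eqref{stable} and Lemma \ref{lem:law}. The cell of $U_0$ borders the lower wall. For $j\geq1$, the cell of $U_j$ borders the wall opposite to $X_j$. In each case the velocity is parallel to that wall, so Lemma \ref{lem:wedge} applies.

The cell of $U_1$ lies in a strip along the upper wall and disappears as $t\downarrow0$. Hence the initial data on the wedge are $U_0$, as required. The density at the origin is $1/\tau_J^*$, so different $J$ give different solutions.
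\end{proof}

\begin{rem}
The first two solutions can be checked by hand. We have $X_1=(\frac18,0)$, $X_2=(\frac1{72},\frac1{72})$, and
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
&U_0&U_1&U_2&U_1^*&U_2^*\\\hline
\rho&\frac1{17}&1&\frac{73}8&17&584\\
v&(-2,0)&(-1,-1)&(-\frac78,0)&(0,0)&(0,0)\\
p-p_1&-\frac18&0&\frac{73}{64}&\frac{17}8&\frac{4745}{576}
\end{array}
\]
Both have the same incident shock at $X_1$. The solution $U_0,U_1,U_1^*$ uses the strong regular reflection there. The solution $U_0,U_1,U_2,U_2^*$ uses the weak one.
\end{rem}

\section{The Stopping Shock}\label{sec:stop}

We return to a general convex equation of state. Every shock, seen from the gas behind it, brings to rest a stream that approaches along the normal with speed $w=q_--q_+$. In that frame the shock has speed $\sigma=q_+$. In this section we omit the subscript of the upstream state and write $q=w+\sigma$.

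\begin{lemma}\label{lem:stop}
Near an admissible shock with $D\neq0$, the speed $\sigma$ and the downstream state are smooth functions of $(\tau,S,w)$. For variations with
\begin{equation}\label{var}
dS=0,\qquad dp=-\rho q\,dw
\end{equation}
we have
\begin{equation}\label{dsigma}
d\sigma=-\frac ND\cdot\frac{q^2-c^2}{c^2}\cdot\frac\sigma w\,dw.
\end{equation}
\end{lemma}

\begin{proof}
With $m=\rho(w+\sigma)$, the jump conditions are
\[
p_+=p+mw,\qquad h_+=h+\tfrac12w^2+w\sigma,\qquad \rho_+\sigma=m.
\]
The pair $(p,h)$ is a local coordinate system for thermodynamic states, and
\[
c^2d\rho=(1+\Gamma)\,dp-\Gamma\rho\,dh.
\]
So the first two conditions determine $\rho_+$, and the third is an equation for $\sigma$. Take a variation satisfying \eqref{var}, with $d\sigma$ arbitrary. Then
\[
dm=\rho\Big(1-\frac{q^2}{c^2}\Big)dw+\rho\,d\sigma,\qquad dp_+=w\,dm,\qquad dh_+=w\,d\sigma.
\]
Since $\kappa=\sigma w/c_+^2$, we obtain
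\[
d(\rho_+\sigma-m)=\rho_+(1-\Gamma\kappa)\,d\sigma-N\,dm=\rho(r-1)D\,d\sigma+\rho N\,\frac{q^2-c^2}{c^2}\,dw.
\]
The coefficient of $d\sigma$ is not zero, so the implicit function theorem applies. Setting the expression to zero and using $r-1=w/\sigma$ gives \eqref{dsigma}.
\end{proof}

Thus $D\neq0$ is the condition for local unique solvability of the 1d piston problem. Under Assumption \ref{as:baro} we always have $D=1+M^2>0$. In that case $\sigma$ is defined for all $\tau>\tmin$ and $w>0$, because the equation $w^2=(P(\tau_+)-P(\tau))(\tau-\tau_+)$ has exactly one root $\tau_+<\tau$.

\begin{lemma}\label{lem:soft}
Let Assumption \ref{as:baro} hold. If \eqref{soft} fails, then $\Delta>0$ for every admissible shock. If \eqref{soft} holds at $\rho_+$, then $\Delta$ takes both signs on the shocks with downstream density $\rho_+$.
\end{lemma}

\begin{proof}
Here $\Delta=2+M^2-\kappa$ and $\kappa=(p_+-p_-)/(\rho_+p'(\rho_+))$. If \eqref{soft} fails, then $\kappa<2$. If it holds at $\rho_+$, let $\rho_-\downarrow0$. Then $\kappa$ tends to a limit greater than $2$ and $M^2=\kappa/(r-1)\to0$, so eventually $\Delta<0$. As $\rho_-\uparrow\rho_+$, we have $\kappa\to0$, so $\Delta>0$.
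\end{proof}

\section{General Equations of State}\label{sec:gen}

We now use narrow wedges. Write $\mathbf e_\alpha=(\cos\alpha,\sin\alpha)$.

\subsection{Two Ways to Stop a Stream}

\begin{theorem}\label{th:full}
Let Assumption \ref{as:convex} hold. Suppose there is a continuous one-parameter family of admissible shocks on which $D>0$ and $\Delta$ takes both signs. Then for every sufficiently large $k$ there are Riemann data for \eqref{euler}, constant on $2k$ sectors, with two different piecewise constant entropy solutions.
\end{theorem}

\begin{proof}
We may assume that the parameter interval is compact and that $\Delta$ has opposite signs at its ends. Take a shock of the family, with upstream state $(\tau,S)$, upstream sound speed $c$, and speeds $q=q_-$, $s=q_+$, $w=q-s$. Let $U_1$ be the state $(\tau,S)$ with velocity $v_1=-w\mathbf e_\alpha$, and put $X=(s/\cos\alpha,0)$.

\emph{The data.} The vector $X-v_1$ makes an angle in $]0,\alpha[$ with the lower wall, so the ray from $X$ in this direction stays in the wedge. Below the ray, put the state $(\tau,S)$ with velocity $X$. Above it, put $U_1$. The line of the ray contains both velocities, so the ray is a contact. It remains to fill in a neighbourhood of the origin.

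\emph{The first solution.} The line $\xi\cdot\mathbf e_\alpha=s$ passes through $X$. Place the given shock on it, and let the gas behind it be at rest. Lemma \ref{lem:wedge} gives an entropy solution.

\emph{The second solution.} We turn $U_1$ parallel to the lower wall by a weak shock through $X$. By Lax's theorem \cite{L}, the shocks with upstream state $(\tau,S)$ and small pressure jump $\varepsilon>0$ are admissible and form a smooth curve through $\varepsilon=0$. On this curve $[S]=O(\varepsilon^3)$, and the upstream normal speed $\hat q(\varepsilon)$ satisfies $\hat q(0)=c$. If the normal is $\nu=(\sin\omega,\cos\omega)$, the downstream velocity is $v_2=v_1+\varepsilon\tau\nu/\hat q$. We require that the shock pass through $X$ and that $v_2$ be horizontal:
\begin{equation}\label{turn}
\frac{s\sin\omega}{\cos\alpha}+w\sin(\omega+\alpha)=\hat q(\varepsilon),\qquad \frac{\varepsilon\tau\cos\omega}{\hat q(\varepsilon)}=w\sin\alpha.
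\end{equation}
For $\alpha=0$ these equations are solved by $\varepsilon=0$ and $\omega=\omega_0:=\arcsin(c/q)$. The Jacobian with respect to $(\omega,\varepsilon)$ is triangular there, with diagonal entries $q\cos\omega_0$ and $\tau c^{-1}\cos\omega_0$. So \eqref{turn} has a smooth solution for small $\alpha$, and $\varepsilon>0$ for $\alpha>0$. Call the downstream state $U_2$ and write $v_2=(-w_2,0)$. Then
\[
w_2=w\cos\alpha-w\sin\alpha\tan\omega=w-\alpha w\tan\omega_0+O(\alpha^2),\qquad \varepsilon=\alpha\rho qw\tan\omega_0+O(\alpha^2).
\]
To first order in $\alpha$ this is a variation of the form \eqref{var}. Also $(q^2-c^2)/c^2=\cot^2\omega_0$. By Lemma \ref{lem:stop}, the shock that stops $U_2$ has speed
\[
\sigma_2=s+\alpha s\cot\omega_0\,\frac ND+O(\alpha^2).
\]
On the other hand, the weak shock meets the upper wall at a point $Q$ with first coordinate
\[
Q_1=\frac{s\sin\omega}{\sin(\omega+\alpha)}=s-\alpha s\cot\omega_0+O(\alpha^2).
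\]
Therefore
\begin{equation}\label{mismatch}
\sigma_2-Q_1=\alpha s\cot\omega_0\,\frac\Delta D+O(\alpha^2).
\end{equation}

By compactness all of this is uniform along the family, and the left side of \eqref{mismatch} depends continuously on the parameter. If $\alpha=\pi/k$ is small, it has opposite signs at the two ends. Hence $\sigma_2=Q_1$ for some member of the family, and we choose that member.

Put $U_2$ in the triangle with vertices $X$, $Q$ and $(Q_1,0)$. Place the stopping shock on the line $\xi_1=Q_1$, with gas at rest behind it. This shock is admissible, because it is close to the given one. Lemma \ref{lem:wedge} gives a second entropy solution. It agrees with the first outside a bounded set and differs from it on the cell of $U_2$.
\end{proof}

\subsection{Removing the Contacts}

Under Assumption \ref{as:baro}, the contact can be replaced by finitely many shocks.

\begin{lemma}\label{lem:out}
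Let Assumption \ref{as:baro} hold. Let a state have velocity $v=-w\mathbf e_\alpha$ with $w>0$, and let $X=(R,0)$, $R>0$, satisfy $|X-v|>c$. Then there is a chain of finitely many admissible shocks with the following properties. It starts at $X$, with the given state as its downstream state. It runs outward, alternating between the walls, and ends with a ray in the wedge. Each new cell has velocity parallel to the wall it borders.
\end{lemma}

\begin{proof}
\emph{One step.} Let $Z=|X-v|$, and let $\theta\in\;]0,\alpha[$ be the angle of $X-v$ with the lower wall. For $\tilde\tau>\tau$ set
\[
m^2=\frac{P(\tau)-P(\tilde\tau)}{\tilde\tau-\tau},\qquad q_+=m\tau<c,\qquad q_-=m\tilde\tau,\qquad b=\sqrt{Z^2-q_+^2}.
\]
The angle $\arctan(q_-/b)-\arctan(q_+/b)$ tends to $0$ as $\tilde\tau\downarrow\tau$. It tends to $\pi/2$ as $\tilde\tau\to\infty$, since then $q_+\to0$ and $q_-\to\infty$. Choose $\tilde\tau$ so that it equals $\theta$, and put
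\[
\beta=\arctan(q_-/b)=\theta+\arcsin(q_+/Z).
\]
With $\nu=(\sin\beta,-\cos\beta)$ we have $X-v=b\,\mathbf e_\beta+q_+\nu$. Define $\tilde v$ by $X-\tilde v=b\,\mathbf e_\beta+q_-\nu$. This vector points along the positive horizontal axis and is longer than $Z>R$. Hence $\tilde v=(-\tilde w,0)$ with $\tilde w>0$. The ray from $X$ in the direction $\mathbf e_\beta$ is an admissible shock from $(\tilde\tau,\tilde v)$ to $(\tau,v)$.

If $\beta\leq\alpha$, the ray stays in the wedge and we stop. Otherwise it meets the upper wall at $\tilde X=\tilde R\mathbf e_\alpha$, where
\begin{equation}\label{radii}
\tilde R=\frac{R\sin\beta}{\sin(\beta-\alpha)}>\frac R{\cos\alpha}.
\end{equation}
Since $|\tilde X-\tilde v|\geq q_->\tilde c$, we can exchange the walls and repeat.

\emph{Termination.} Suppose the process never stops. Then $Z>R\to\infty$ by \eqref{radii}. We have $q_-=(R+\tilde w)\sin\beta$ and $q_+=(\tilde R+w)\sin(\beta-\alpha)$, so conservation of mass reads
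\[
\tilde\rho\tilde R(R+\tilde w)=\rho R(\tilde R+w).
\]
With \eqref{radii}, this shows that $\rho R(R\cos\alpha+w)$ increases at each step. Hence $\tau\leq CZ^2$ for a constant $C$. As $\tau$ is increasing, either $c$ stays bounded or \eqref{csmall} applies. In both cases $c/Z\to0$, so $\beta-\theta\to0$. Because $\theta<\alpha<\beta$, both angles tend to $\alpha$.

The tangential velocity is continuous, so $\tilde w\cos\beta=w\cos(\beta-\alpha)$. Thus
\[
\frac{\tilde w/\tilde R}{w/R}=\frac{\sin2(\beta-\alpha)}{\sin2\beta}\to0,
\]
and $w/R\to0$. But then $\tan\theta=w\sin\alpha/(R+w\cos\alpha)\to0$, which contradicts $\theta\to\alpha$.
\end{proof}

\begin{theorem}\label{th:baro}
Let Assumption \ref{as:baro} and \eqref{soft} hold. For every sufficiently large $k$ there are Riemann data, constant on at most $2k$ sectors, with two different piecewise constant entropy solutions all of whose edges are admissible shocks. This holds for the isentropic system and for \eqref{euler}.
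\end{theorem}

\begin{proof}
By Lemma \ref{lem:soft}, the proof of Theorem \ref{th:full} applies. In it $|X-v_1|\geq q>c$, so Lemma \ref{lem:out} can be used in place of the contact. The new cells are common to both solutions. For \eqref{euler}, assign $S$ in the outermost cell and proceed inward by Lemma \ref{lem:jump}(b).
\end{proof}

Theorem \ref{th:baro} applies to $p=\rho^\gamma$ with $0<\gamma<1/2$. The appendix shows that it applies to isothermal van der Waals gases, and that Theorem \ref{th:full} applies to van der Waals gases with large heat capacity.

\section{Radial Solutions}\label{sec:rad}

In this section Assumption \ref{as:baro} holds, and we consider the isentropic system with data
\begin{equation}\label{noh}
\rho=\rho_0,\qquad v=-w_0\,x/|x|,\qquad w_0>0.
\end{equation}
A \emph{radial self-similar} solution has the form $\rho=\rho(y)$, $v=-w(y)\,x/|x|$, where $y=|x|/t$. As in \cite{ER1,ER2}, we assume no regularity beyond boundedness.

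\subsection{Pointwise Information}

Put $q=y+w$, $m=\rho q$, $\Pi=p+\rho q^2$ and $B=E+p\tau+\frac12q^2$. The conservation laws become
\begin{equation}\label{rad}
(ym)'=2y\rho,\qquad \Pi'=3m-\frac{mq}y\qquad(y>0).
\end{equation}
So $m$ and $\Pi$ are locally Lipschitz. By boundedness, $ym=2\int_0^y\eta\rho(\eta)\,d\eta$, so $m>0$. The energy flux across a circle $y=\text{const}$ is $-mB+y\Pi-\frac12my^2$. The entropy inequality therefore implies that $(mB)'$ is locally bounded from below.

The function $\tau\mapsto P(\tau)+m^2\tau$ is strictly convex and tends to $\infty$ at both ends of its domain. Let
\[
G=\Pi-\min_\tau\big(P(\tau)+m^2\tau\big)\geq0.
\]
Where $G>0$, the equation $P(\tau)+m^2\tau=\Pi$ has two roots, which depend smoothly on $(m,\Pi)$. The smaller root is \emph{subsonic} ($q<c$) and the larger is \emph{supersonic} ($q>c$). By \eqref{area}, the supersonic root has the larger value of $B$. Where $G=0$ the roots merge and $q=c$. We call such points \emph{sonic}.

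\begin{lemma}\label{lem:reg}
After modification on a null set, a radial self-similar entropy solution has the following properties.

(a) On each component of $\{G>0\}$ it has at most one jump, with the subsonic side on the left. Elsewhere in $\{G>0\}$ it is smooth and satisfies
\begin{equation}\label{ode}
w'=\frac{c^2w}{y(q^2-c^2)},\qquad \tau'=\frac{\tau qw}{y(q^2-c^2)}.
\end{equation}

(b) At a sonic point it is continuous and $w=0$.
\end{lemma}

\begin{proof}
Locally, $mB$ is the sum of a non-decreasing function and a Lipschitz function. So it has one-sided limits and jumps only upward. On $\{G>0\}$ it takes one of two distinct continuous values. Hence switches between the roots are isolated, and each goes from subsonic to supersonic. This leaves at most one switch per component. Away from it, \eqref{rad} is a smooth ODE, equivalent to \eqref{ode}.

At a sonic point the two roots have the same limit, so the solution is continuous there. By \eqref{rad}, $G$ is differentiable at that point, with
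\begin{equation}\label{Gp}
G'=\Pi'-2qm'=mw/y.
\end{equation}
Since $G$ has a minimum there, $w=0$.
\end{proof}

In the variable $1/y$, the system \eqref{ode} is smooth at $1/y=0$. It therefore has a unique solution with limit $(w_0,1/\rho_0)$ at infinity, and this solution depends continuously on the data. We call it the \emph{inflow}, and consider it on the maximal interval $I=\;]y_*,\infty[$ on which it is supersonic. On $I$ we have $w>0$, and $w$ and $\tau$ are increasing. Define
\[
F(y)=\sigma(\tau(y),w(y))-y\qquad(y\in I).
\]
Then $F\to-\infty$ as $y\to\infty$. At a zero of $F$, the variation given by \eqref{ode} satisfies \eqref{var}. So Lemma \ref{lem:stop} gives
\begin{equation}\label{Fp}
F'=-\frac ND-1=-\frac\Delta D\qquad\text{wherever }F=0.
\end{equation}

\subsection{Structure of Solutions}

\begin{lemma}\label{lem:struct}
Radial self-similar entropy solutions with data \eqref{noh} correspond one-to-one to zeros $s$ of $F$. The solution equals the inflow for $y>s$, and is constant and at rest for $y<s$.
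\end{lemma}

\begin{proof}
Each zero gives such a solution, by Lemma \ref{lem:jump}. Conversely, take any solution. It is supersonic for large $y$. It is subsonic for small $y$, where $q=O(y)$. Let $]s,\infty[$, with $s>0$, be the maximal interval on which it is smooth and supersonic. By Lemma \ref{lem:reg} it equals the inflow there.

We claim that $s$ is not sonic. Otherwise $w(s)=0$ and $c(s)=s$. Let $z=y-s$ be small and positive. We have $m'\to\rho(s)$ as $z\downarrow0$, while $d\tau/dw=\tau q/c^2$ and $P''$ are bounded below by positive constants. Hence, for some $b>0$,
\[
q^2-c^2=\tau^2\big(m^2+P'(\tau)\big)\geq\tfrac32sz+bw.
\]
Since $c^2/y\to s$, the first equation in \eqref{ode} gives both $w'\leq C$ and $w'\leq3w/(4z)$. The first bound implies $w\leq Cz$. The second, together with $w>0$, implies $w\geq z^{3/4}/C$. This is a contradiction.

So there is a jump at $s$. Let $]s_0,s[$ be the maximal interval to its left on which the solution is smooth and subsonic. By Lemma \ref{lem:reg}(a), $s_0$ is either $0$ or sonic. In both cases $yw\to0$ as $y\downarrow s_0$. But by \eqref{ode},
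\[
(yw)'=-\frac{q^2}{c^2-q^2}\,w,
\]
so $|yw|$ is non-increasing on $]s_0,s[$. Hence $w=0$ and $\tau$ is constant there. Then $q=y<s<c$ on this interval, so $s_0$ is not sonic and $s_0=0$. The jump at $s$ stops the inflow, which means $F(s)=0$.
\end{proof}

\begin{lemma}\label{lem:inflow}
Every supersonic state with $w>0$, prescribed at a point $y=s>0$, lies on the inflow for some data \eqref{noh}.
\end{lemma}

\begin{proof}
Solve \eqref{ode} for $y\geq s$. The quantities $w$, $\tau$ and $ym$ increase, and $p'=-mw'$. On a bounded interval $m$ is bounded below and $p>0$. So $w$ is bounded, and then so is $\tau=q/m$. At a first sonic point, \eqref{Gp} would give $G'>0$, although $G>0$ just before it. Thus the solution exists and is supersonic for all $y\geq s$.

Since $ym$ increases, $\tau\leq Cqy\leq Cq^2$. Either $\tau$ is bounded or \eqref{csmall} applies, so $c/q\to0$. For large $y$ we get $w'\leq w/(2y)$, hence $w=O(y^{1/2})$. Then $\tau'/\tau\leq2w/y^2$ is integrable, and $\tau$ has a finite limit. Finally $w'/w=O(y^{-3})$, so $w$ has a finite positive limit.
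\end{proof}

\subsection{The Sharp Criterion}

\begin{theorem}\label{th:radial}
Let Assumption \ref{as:baro} hold.

(a) If $\rho p'(\rho)\geq\frac12p(\rho)$ for all $\rho$, then any data \eqref{noh} have at most one radial self-similar entropy solution.

(b) Otherwise there is a non-empty open set of $(\rho_0,w_0)$ with at least two such solutions. Each of them is smooth for $t>0$, apart from one circular admissible shock.
\end{theorem}

\begin{proof}
In case (a), Lemma \ref{lem:soft} and \eqref{Fp} show that $F'<0$ at every zero of $F$. So $F$ has at most one zero on the interval $I$, and Lemma \ref{lem:struct} applies.

In case (b), take an admissible shock with $\Delta<0$, and let $s=q_+$. By Lemma \ref{lem:inflow}, its upstream state, with $w=q_--q_+$, is the value at $s$ of some inflow. Then $F(s)=0$ and $F'(s)>0$. Since $F\to-\infty$, there are $y_1<y_2<y_3$ in $I$ with
\[
F(y_1)<0<F(y_2),\qquad F(y_3)<0.
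\]
These inequalities persist for nearby data, so $F$ has at least two zeros.
\end{proof}

\section{Comparison to the Steady Case and to the Ideal Gas}\label{sec:comp}

Near each of its vertices, and in a frame moving with that vertex, each of our piecewise constant solutions is steady and self-similar. The local pieces are therefore flows of the kind studied in \cite{ER1,ER2,R}. Forward uniqueness in \cite{ER1,ER2} rests on the flow being supersonic, so that one space direction can serve as time. In the $\xi$-plane there is a subsonic region around the origin. Its boundary is not determined by marching inward from the data, and our examples show that the jump conditions do not determine it either.

For an ideal gas with adiabatic exponent $\gamma$ we have $\Gamma=\gamma-1$ and $\kappa=[p]/(\gamma p_+)$. Hence $N=p_-/p_+>0$ and $\Delta>0$ for all shocks, and Theorem \ref{th:full} does not apply. For $1<\gamma<2$ there is also a global obstruction. Suppose two bounded self-similar weak solutions agree outside a bounded set $\Omega$, and the first is at rest in $\Omega$. Subtract the equations. Test the energy equation with $1$ and the momentum equation with $\xi$. Eliminating the pressures, we find that the second solution satisfies
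\[
3\int_\Omega\rho v\cdot\xi\,d\xi=(2-\gamma)\int_\Omega\rho|v|^2\,d\xi.
\]
So it is either at rest in $\Omega$ or moves outward somewhere, whereas in all our examples the gas in $\Omega$ is at rest or moves inward. Elling's numerical example \cite{E} has a polytropic gas and steady initial data. Whether it can be made rigorous remains open.

\appendix

\section{Calculations for the van der Waals Gas}

In reduced variables, with $\tau>1/3$ and temperature $\vartheta$, the pressure is
\[
p=\frac{8\vartheta}{3\tau-1}-\frac3{\tau^2}.
\]
First let $\vartheta$ be constant, and call this function $P(\tau)$. Then $P''>0$ everywhere if and only if
\[
\vartheta>\max_{\tau>1/3}\frac{(3\tau-1)^3}{8\tau^4}=\frac{2187}{2048}\approx1.068,
\]
the maximum being attained at $\tau=4/3$. As $P$ and $P'$ vanish at infinity, Assumption \ref{as:baro} then holds. At $\tau=1$ we have $p=4\vartheta-3$ and $\rho p'(\rho)=6\vartheta-6$. So \eqref{soft} holds if $\vartheta<9/8$. Theorems \ref{th:baro} and \ref{th:radial}(b) therefore apply for
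\[
2187/2048<\vartheta<9/8.
\]

For the full equations, let $\delta>0$ be the ratio of the gas constant to the heat capacity at constant volume. Then
\[
e=\frac{8\vartheta}{3\delta}-\frac3\tau,\qquad \vartheta=(3\tau-1)^{-\delta}\exp(\delta S),\qquad T=\tfrac83\vartheta,\qquad \Gamma=\frac{3\delta\tau}{3\tau-1}.
\]
On the domain $\vartheta>2187/2048$ we have $e_{SS}>0$ and $e_{\tau\tau}-e_{\tau S}^2/e_{SS}=-P'>0$, where $P$ is the isotherm through the given state. Also
\[
p_{\tau\tau}=\frac{72(1+\delta)(2+\delta)\vartheta}{(3\tau-1)^3}-\frac{18}{\tau^4}>P''>0.
\]
So Assumption \ref{as:convex} holds.

Fix $\tau_+=1$ and $\vartheta_+=1.1$. By Lemma \ref{lem:soft}, there is a compact interval of values $\tau_->1$ at whose ends the isothermal shocks have opposite signs of $\Delta$. For $\tau_-$ in this interval, the Hugoniot relation of the full equations is
\[
\frac8{3\delta}[\vartheta]-3[1/\tau]=\tfrac12(p_-+p_+)(\tau_--\tau_+).
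\]
It is linear in $\vartheta_-$ and gives $\vartheta_-=\vartheta_++O(\delta)$. As $\delta\to0$, the quantities $p_\pm$, $c_\pm$ and $q_\pm$ converge uniformly to their isothermal values, and $\Gamma\to0$. Since $[S]=\delta^{-1}[\log\vartheta]+[\log(3\tau-1)]$, the Hugoniot relation also shows that $T_+[S]$ converges to the positive number $A$ in \eqref{area}. Hence for small $\delta$ these shocks are admissible, $D>0$ on the whole family, and $\Delta$ takes both signs. Theorem \ref{th:full} applies.

\end{document}
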